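\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\bar{\bQ}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hQ}{\widehat{\mathcal{Q}}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\et}{\quad\text{and}\quad}

\begin{document}

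\baselineskip=16pt

\title[Values of $G$-functions at several points]
{Algebraic relations between values of $G$-functions at several points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the polynomial relations of bounded degree between the
values of $G$-functions at several algebraic points close to the origin
all come from functional relations along an algebraic curve. The points
need not be related in any way, their heights may have different orders
of magnitude, and the place may be Archimedean or $p$-adic. We apply
this to polylogarithms and to periods of elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The theory of $G$-functions, begun by Siegel \cite{Si} and developed by
Galochkin \cite{Ga}, Bombieri \cite{Bo} and the Chudnovskys \cite{CC},
shows that the values of the polylogarithms
\[
 \Li_k(z)=\sum_{n=1}^\infty \frac{z^n}{n^k}
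 \qquad (1\le k\le N)
\]
at the point $1/b$ satisfy no algebraic relation of a given degree, once
the integer $b$ is large enough. Much less is known about values at
several points. One may apply the general theory to the functions
$\Li_k(\alpha_1z),\dots,\Li_k(\alpha_mz)$, and explicit Hermite--Pad\'e
approximations give sharper results of this kind. See Rhin and Toffin
\cite{RT}, Hata \cite{Ha}, and David, Hirata-Kohno and Kawashima
\cite{DHK}. However, $b$ must then be large in terms of the heights of
the $\alpha_i$. This says nothing about the values at $1/a$ and $1/b$
for two unrelated large integers $a$ and $b$. By a different method,
Calegari, Dimitrov and Tang \cite[Theorem C]{CDT} proved that
$\log(1+1/a)\log(1+1/b)$ is irrational when $|a/b-1|<10^{-6}$.

The problem that we address is to remove every such link between the
points. To our knowledge, even the irrationality of
$\Li_2(1/a)+\Li_2(1/b)$ for all large $a$ and $b$ was open. Our result
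in this simplest situation is the following.

\begin{proposition}
\label{intro:prop:two}
For any positive integers $N$ and $\delta$, there exists $b_0$ with the
following property. If $a,b\in\bZ$ satisfy $|a|,|b|\ge b_0$, $a\neq b$
and $a+b\neq1$, then the $2N$ numbers
\[
 \Li_k(1/a),\quad \Li_k(1/b)\qquad(1\le k\le N)
\]
satisfy no non-zero polynomial relation of degree at most $\delta$
over $\bQ$.
\end{proposition}

The condition $a+b\neq1$ is needed because $\Li_1(1/a)=-\Li_1(1/b)$ when
it fails. With more points, further relations appear, such as
\[
 \log\Big(1+\frac1b\Big)
 =\log\Big(1+\frac1{2b}\Big)+\log\Big(1+\frac1{2b+1}\Big).
\]
Both examples are specializations of identities between functions on an
algebraic curve through the origin. Our main result,
Theorem \ref{res:main}, says that there is no other source of relations
of bounded degree, for arbitrary $G$-functions. It is an analog, for
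several independent points, of the lifting theorem of Beukers \cite{Be}
for $E$-functions.

The theorem applies to algebraic points, at any place $v$ of a number
field $K$. For $\kappa>0$, we say that $\xi\in K^\times$ is
\emph{$\kappa$-small at $v$} if
\[
 |\xi|_v\le H(\xi)^{-\kappa},
\]
where $H(\xi)$ is the absolute Weil height of $\xi$. Thus a non-zero
fraction $a/b$ in lowest terms with $|a|\le b^{1-\kappa}$ is
$\kappa$-small at the real place. The exponent $\kappa$ may be as small
as one likes in what follows.

\begin{proposition}
\label{intro:prop:polylog}
Let $m,N,d,\delta$ be positive integers and let $\kappa>0$. There exists
$H_0$ with the following property. Let $K$ be a number field of degree
at most $d$, let $v$ be a place of $K$, and let $\xi_1,\dots,\xi_m\in K$
be $\kappa$-small at $v$ with heights at least $H_0$. If
$1-\xi_1,\dots,1-\xi_m$ are multiplicatively independent, then the $mN$
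elements
\[
 \Li_k(\xi_i)\qquad(1\le i\le m,\ 1\le k\le N)
\]
of $K_v$ satisfy no non-zero polynomial relation of degree at most
$\delta$ over $K$.
\end{proposition}

For $N=1$, this is the algebraic independence of logarithms, in bounded
degree and for numbers close to $1$. For instance, four such
multiplicatively independent numbers $\alpha_i$ satisfy
$\log\alpha_1\log\alpha_4\neq\log\alpha_2\log\alpha_3$, as predicted by
the complex and $p$-adic four exponentials conjectures. A proof of
Schanuel's conjecture has recently been announced \cite{OA}. That
conjecture contains the case of the proposition where $N=1$ and $v$ is
Archimedean, but not the other cases. We have not seen that manuscript
and make no use of it.

Our second example concerns the Legendre curves
$E_\xi\colon y^2=x(x-1)(x-\xi)$ and the series
$f(z)={}_2F_1(1/2,1/2;1;z)$. At an Archimedean place, $\pi f(\xi)$ and
$\pi f'(\xi)$ give a period of $E_\xi$ and the corresponding
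quasi-period.

\begin{proposition}
\label{intro:prop:elliptic}
Let $m,d,\delta$ be positive integers and let $\kappa>0$. There exists
$H_0$ with the following property. Let $K$ be a number field of degree
at most $d$, let $v$ be a place of $K$, and let $\xi_1,\dots,\xi_m\in K$
be $\kappa$-small at $v$ with heights at least $H_0$. If the curves
$E_{\xi_i}$ are pairwise non-isogenous over $\Qbar$, then the $2m$
elements $f(\xi_i)$, $f'(\xi_i)$ of $K_v$ satisfy no non-zero polynomial
relation of degree at most $\delta$ over $K$.
\end{proposition}

The proofs proceed by contradiction and do not provide numerical values
for $b_0$ or $H_0$. Throughout, we write $\bN=\{0,1,2,\dots\}$ and
$\bN_+=\{1,2,\dots\}$.

\section{Statement of the main result}
\label{sec:res}

Let $K$ be a number field. For each place $w$ of $K$, we normalize
$|\ |_w$ so that it extends one of the usual absolute values of $\bQ$,
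and we put $\mu_w=[K_w:\bQ_w]/[K:\bQ]$. We denote by $\bC_w$ the
completion of an algebraic closure of $K_w$, and we view $\Qbar$ as a
subfield of $\bC_w$. We first recall three known results.

\subsection{Heights and Siegel's lemma}
For a finite family $x$ of elements of $K$, let $|x|_w$ be the largest
absolute value of its members, and let
\[
 h(x)=\sum_w\mu_w\log\max\{1,|x|_w\}.
\]
This applies to matrices, to polynomials and to finite families of
polynomials, through their coefficients. For $x\in K^\times$, we have
$h(x)=\log H(x)$, and Liouville's inequality reads
\begin{equation}
 \label{res:eq:Liouville}
 \big|\log|x|_w\big|\le[K:\bQ]\,h(x).
\end{equation}
We use the following consequence of \cite{BV} (see also
\cite[\S2.9]{BG}), where $D_K$ is the discriminant of $K$.

\begin{theorem}[Bombieri and Vaaler]
\label{res:thm:Siegel}
Let $\mathcal{A}$ be a matrix over $K$ with $n$ columns, whose kernel
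has dimension at least $n/c$ for some $c\ge1$. Then this kernel contains
a non-zero point $x$ with
$h(x)\le c\,(h(\mathcal{A})+\log n)+\log|D_K|$.
\end{theorem}

\subsection{$G$-functions}
\label{subsec:G}
A \emph{$G$-function} is a series $\sum a_nz^n$, with coefficients in a
number field, which satisfies a non-zero linear differential equation
over $\Qbar(z)$ and has the following growth. For some $c\ge1$, the
conjugates of $a_n$ and a common denominator of $a_0,\dots,a_n$ have
absolute values at most $c^{n+1}$. In particular $|a_n|_w\le c^{n+1}$ at
every place $w$.

We fix $G$-functions $f_1,\dots,f_N$ with coefficients in a number field
$K_0$. We assume that $1,f_1,\dots,f_N$ are linearly independent over
$\Qbar(z)$ and that the column $\mathbf{f}=(1,f_1,\dots,f_N)^t$
satisfies
\[
 \mathbf{f}'=A\mathbf{f}
\]
for a matrix $A$ over $K_0(z)$. Any finite set of $G$-functions lies in
the $\Qbar(z)$-span of such a family. We choose a non-zero polynomial
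$S\in K_0[z]$, with integral coefficients, such that $SA$ has polynomial
entries. We put $A_0=I$ and $A_{n+1}=A_n'+A_nA$, so that $S^nA_n$ has
polynomial entries.

\begin{theorem}[Chudnovsky]
\label{res:thm:Chudnovsky}
There exist $c_0\ge\max\{1,\deg S\}$ and positive integers
$\sigma_n\le c_0^n$ such that, for each $n\in\bN$,
\begin{itemize}
\item[(i)] the entries of $\sigma_nS^lA_l/l!$ have integral
 coefficients for $l=0,\dots,n$;
\item[(ii)] $\deg(S^nA_n)\le c_0n$, and $|S^nA_n/n!|_w\le c_0^n$ at each
 Archimedean place $w$.
\end{itemize}
\end{theorem}

Part (i) is Galochkin's condition, established in \cite{CC} (see also
\cite[Chapter VI]{An} and \cite[Chapter VIII]{DGS}). Part (ii) follows
from the recurrence for $A_n$.

\subsection{The product theorem}
Consider variables $t=(t^{(1)},\dots,t^{(s)})$ divided into blocks of
sizes $r_1,\dots,r_s\ge1$, and put $r=r_1+\cdots+r_s$. For
$\gamma\in\bN^r$, let $|\gamma|$ be the sum of its coordinates and
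$|\gamma|_g$ the sum of those in the $g$-th block.

\begin{theorem}[Faltings, Evertse]
\label{res:thm:product}
For each $\epsilon\in(0,1]$, there exists $c\ge1$, depending only on
$\epsilon$ and $r_1,\dots,r_s$, with the following property. Let
$L_1,\dots,L_s\in\bN_+$ satisfy $L_g\ge cL_{g+1}$ for $g=1,\dots,s$,
where $L_{s+1}=1$. Let $\Delta\in K[t]$ be non-zero, of degree at most
$L_g$ in $t^{(g)}$, and let $\tau\in K^r$. Suppose that the coefficient
of $(t-\tau)^\gamma$ in $\Delta$ vanishes whenever
$\sum_g|\gamma|_g/L_g<\epsilon$. Then there exist an index $g$ and a
non-zero $G\in K[t^{(g)}]$ such that
\[
 G(\tau^{(g)})=0,\quad \deg G\le c
 \et
 L_g\,h(G)\le c\,\big(L_1+\cdots+L_s+h(\Delta)\big).
\]
\end{theorem}

This is the product theorem of \cite[\S3]{Fa}, in the form given by the
corollary to Theorems 1 and 2 of \cite{Ev}. To include the case $s=1$,
one adds a factor $\mathbb{P}^1$ on which $\Delta$ does not depend. The
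result is stated there for a proper subvariety of $\mathbb{P}^{r_g}$
containing $\tau^{(g)}$, whose degree and height satisfy the above
bounds. Its Chow form provides a polynomial over $\Qbar$ which vanishes
on it and obeys bounds of the same shape. To obtain a polynomial over
$K$, one takes an element of the reduced echelon basis of the space
spanned by the conjugates of that polynomial over $K$.

\subsection{The main result}
\label{subsec:main}
Let $K\supseteq K_0$, let $v$ be a place of $K$, and let
$\xi_1,\dots,\xi_m\in K^\times$ lie in the open $v$-adic disks of
convergence of all the $f_j$. Let $\Lambda$ be a polynomial over $K$ in
$mN$ variables $Y_{ij}$ which vanishes at the point $(f_j(\xi_i))$ of
$K_v^{mN}$. We say that $\Lambda$ \emph{lifts to a curve} if there exist
a smooth irreducible affine curve $C$ over $\Qbar$, points
$o,o'\in C(\Qbar)$, regular functions $x_1,\dots,x_m$ on $C$, and a
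polynomial $\tilde\Lambda$ in the $Y_{ij}$ whose coefficients are
regular functions on $C$, such that
\begin{itemize}
\item[(i)] $x_i(o)=\xi_i$ and $x_i(o')=0$ for $i=1,\dots,m$;
\item[(ii)] $\tilde\Lambda$ specializes to $\Lambda$ at the point $o$;
\item[(iii)] $\tilde\Lambda\big((f_j\circ x_i)_{i,j}\big)=0$ on a
 neighborhood of $o$ in $C(\bC_v)$.
\end{itemize}
By (i), none of the functions $x_i$ is constant.

\begin{theorem}
\label{res:main}
Let $f_1,\dots,f_N$ be as in \S\ref{subsec:G}, let
$m,d,\delta\in\bN_+$ and let $\kappa>0$. There exists $H_0$ with the
following property. Let $K\supseteq K_0$ be a number field of degree at
most $d$, let $v$ be a place of $K$, and let $\xi_1,\dots,\xi_m\in K$ be
$\kappa$-small at $v$ with heights at least $H_0$. Then every polynomial
over $K$ of degree at most $\delta$ which vanishes at $(f_j(\xi_i))$
lifts to a curve, with $\deg\tilde\Lambda\le\delta$.
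\end{theorem}

The bound $H_0$ depends neither on $v$ nor on the height of the
relation.

In section \ref{sec:variety}, we sort the points by the order of
magnitude of their heights. We then place $\xi=(\xi_1,\dots,\xi_m)$ on a
variety $W$ of bounded degree and comparatively small height, with
$\dim W$ minimal. Restricting to such a variety before applying the
product theorem is the method of Faltings \cite{Fa}.

The differential system transports the coefficients of the relation from
$\xi$ to the nearby points of $W$. We estimate this transport at all
places of $K$ in section \ref{sec:local}. In section \ref{sec:form}, we
replace the coefficients by indeterminates $X$ and work modulo the ideal
of their orbit. This device, and the comparison of Hilbert functions that
goes with it, are adapted from the work of Adamczewski and Faverjon on
Mahler's method \cite{AF}. Homogeneous polynomials of large fixed degree
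in auxiliary variables also underlie the graded Pad\'e approximations of
Chudnovsky \cite{Ch} (see \cite{FR}).

In section \ref{sec:aux}, we construct an approximation of
Hermite--Pad\'e type on $W$ whose order at the origin is an arbitrarily
large multiple of its degree. Section \ref{sec:mult} shows, by means of
a Wronskian and the product theorem, that the resulting function does
not vanish to high order at $\xi$. In section \ref{sec:proof}, one of
its Taylor coefficients is seen to violate Liouville's inequality. The
three propositions of the introduction are deduced in
section \ref{sec:special}.

\section{A subvariety of small height}
\label{sec:variety}

From here to the end of section \ref{sec:proof}, we assume that
Theorem \ref{res:main} fails. So there is a sequence of counterexamples
$(K,v,\xi,\Lambda)$, indexed by an integer $\nu$, along which
$\min_ih(\xi_i)$ tends to infinity. We have $\Lambda\neq0$, since the
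zero polynomial lifts to the line through $0$ and $\xi$. We omit $\nu$
from the notation and pass to subsequences freely. Constants and bounds
are independent of $\nu$, the symbols $O$ and $o$ refer to
$\nu\to\infty$, and all statements are meant for large $\nu$.

We may assume that each ratio $h(\xi_i)/h(\xi_j)$ has a limit in
$[0,\infty]$. We put $i$ and $j$ in the same \emph{group} when this limit
is finite and non-zero. Let $J_1,\dots,J_s$ be the groups, and put
$h_g=\lceil\max_{i\in J_g}h(\xi_i)\rceil$. With a suitable numbering, we
have
\begin{equation}
 \label{variety:eq:scales}
 h_1\to\infty,\quad h_{g+1}/h_g\to\infty
 \et
 |\xi_i|_v\le e^{-\kappa_1h_g}\quad(i\in J_g)
\end{equation}
for a constant $\kappa_1>0$.

Let $z=(z_1,\dots,z_m)$ be variables. A sequence of polynomials over $K$
is \emph{tame} for the group $g$ if its degree is bounded and its height
is $o(h_g)$. Tameness is preserved by sums, products, resultants, and
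division by a non-zero coefficient. By Gelfond's inequality
\cite[\S1.6]{BG}, a factor of a non-zero tame polynomial is tame if one
of its coefficients is $1$.

\begin{lemma}
\label{variety:lemma:coord}
Fix $g$. After passing to a subsequence, there is a unimodular integral
change of the variables $z_i$ $(i\in J_g)$, independent of $\nu$, into a
block $t^{(g)}$ of $r_g$ variables and further variables $y_j$, with the
following properties.
\begin{itemize}
\item[(i)] For each $j$, there is a tame polynomial
 $G_j\in K[t^{(g)},y_j]$, monic in $y_j$, which vanishes at $\xi$ while
 $\partial G_j/\partial y_j$ does not.
\item[(ii)] Along no subsequence is there a non-zero tame polynomial of
 $K[t^{(g)}]$ which vanishes at $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider (i) without the condition on the derivative. It holds with
$r_g=|J_g|$. Choose a subsequence and variables for which it holds with
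$r_g$ minimal.

Suppose that (ii) fails for a polynomial $G$. Since $\deg G$ is bounded,
we may pass to a subsequence and make a fixed unimodular change of the
variables $t^{(g)}$ after which $G$ is a constant multiple of a
polynomial monic in the last variable $t'$. We divide $G$ by this
constant. The resultant of $G$ and $G_j$ with respect to $t'$ is tame,
vanishes at $\xi$, and is monic in $y_j$ up to sign. So $t'$ may be
counted among the variables $y_j$, against the minimality of $r_g$. This
proves (ii).

Finally, replace $G_j$ by an irreducible factor, monic in $y_j$, which
vanishes at $\xi$. Its discriminant is a non-zero tame polynomial of
$K[t^{(g)}]$. By (ii), it does not vanish at $\xi$, and (i) follows.
\end{proof}

We apply the lemma to each group. We write
$t=(t^{(1)},\dots,t^{(s)})=(t_1,\dots,t_r)$, and we denote by $\tau$ the
value of $t$ at $\xi$. The quotient $B$ of $K[z]$ by all the $G_j$ is a
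free $K[t]$-module of bounded rank $q$. A basis is formed by the
monomials in the $y_j$ whose degree in each $y_j$ is smaller than that
of $G_j$. The expression of a polynomial in this basis is its
\emph{normal form}.

\begin{lemma}
\label{variety:lemma:normal}
There are numbers $C_{g,w}\ge1$ with
$\sum_w\mu_w\log C_{g,w}=o(h_g)$ which have the following property. If
$E\in K[z]$ has degree at most $L_g\in\bN_+$ in the variables of the
group $g$ for each $g$, then its normal form $E'$ has degree $O(L_g)$ in
$t^{(g)}$, and $|E'|_w\le|E|_w\prod_gC_{g,w}^{L_g}$ for each place $w$.
\end{lemma}

\begin{proof}
For $i\in J_g$, multiplication by $z_i$ on $B$ is given by a matrix
whose entries are tame polynomials of $K[t^{(g)}]$. The normal form of a
monomial of $E$ is obtained by applying to $1$ at most $L_g$ such
matrices for each $g$. We take for $C_{g,w}$ the maximum of $1$ and of
the norms at $w$ of these matrices, multiplied by a large constant when
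$w$ is Archimedean.
\end{proof}

By Lemma \ref{variety:lemma:coord} (i), the equations $G_j=0$ can be
solved for the $y_j$ near $\xi$. This gives a vector of series
\[
 z(t)\in K[[t-\tau]]^m
 \quad\text{with}\quad z(\tau)=\xi,
\]
in which $z_i(t)$ depends only on $t^{(g)}$ when $i\in J_g$. Let $W$ be
the zero set of the polynomials of $K[z]$ that vanish on $z(t)$. It is
the product of the varieties $W_g$ defined in the same way for each
group, and $\dim W_g=r_g$.

\begin{lemma}
\label{variety:lemma:origin}
The variety $W$ contains the origin. In particular, $r_g\ge1$ for
each $g$.
\end{lemma}

\begin{proof}
Suppose that $0\notin W_g$ along a subsequence. There are at most $q$
points of $W_g$ above $t^{(g)}=0$. So there is a linear form $y$ in the
variables of the group $g$, with bounded integer coefficients, which
vanishes at none of them. Let $G(t^{(g)},Y)$ be the minimal polynomial
of $y$ on $W_g$ over $K(t^{(g)})$. It is a monic factor of the
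characteristic polynomial of multiplication by $y$ on $B$, so it is
tame. The map from $W_g$ to the hypersurface $G=0$ is finite and
dominant, hence surjective. Thus $G(0,0)\neq0$, and
\eqref{res:eq:Liouville} gives $|G(0,0)|_v\ge e^{-o(h_g)}$. On the other
hand, \eqref{variety:eq:scales} yields
\[
 |G(0,0)|_v=\big|G(0,0)-G(\tau^{(g)},y(\xi))\big|_v
 \le e^{-\kappa_1h_g+o(h_g)},
\]
a contradiction. The last assertion follows because $W_g$ also contains
the non-zero point $(\xi_i)_{i\in J_g}$, to which it would be reduced if
$r_g$ were zero.
\end{proof}

For $\gamma\in\bN^r$, we put $\|\gamma\|=\sum_g|\gamma|_gh_g$. The
\emph{index} of a series $\varphi=\sum\varphi_\gamma(t-\tau)^\gamma$ is
\[
 \ind\varphi=\inf\{\|\gamma\|\,;\,\varphi_\gamma\neq0\}.
\]
It does not decrease when $\varphi$ is multiplied by a series, and a
partial derivative lowers it by at most $h_s$.

\section{Local estimates}
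\label{sec:local}

Let $F(z)$ be the column formed by the $M$ monomials of degree at most
$\delta$ in the series $f_j(z_i)$. The coefficients of $\Lambda$ form a
non-zero row $\ell\in K^M$ with
\begin{equation}
 \label{local:eq:relation}
 \ell F(\xi)=0.
\end{equation}
The matrix $A$ induces a system $\partial F/\partial z_i=\Omega_iF$,
where $S(z_i)\Omega_i$ has entries in $K_0[z_i]$. Since $h(\xi_i)$ is
large, we have $S(\xi_i)\neq0$. The series
\begin{equation}
 \label{local:eq:Psi}
 \Psi_i=\sum_{l=0}^\infty\frac{A_l(z_i)}{l!}(\xi_i-z_i)^l
\end{equation}
equals $I$ at $z_i=\xi_i$ and satisfies $\Psi_i'=-\Psi_iA$. By acting on
monomials, $\Psi_1,\dots,\Psi_m$ induce an $M\times M$ matrix $\Psi$ with
\[
 \Psi(\xi)=I
 \et
 \partial\Psi/\partial z_i=-\Psi\Omega_i.
\]
Its entries are fixed polynomials over $\bZ$, of degree at most
$\delta$, in the entries of the $\Psi_i$. We write $\Psi_i(t)$ and
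$\Psi(t)$ for the series obtained by substituting $z=z(t)$.

Given numbers $\beta_{g,w}\ge1$, an integer $n\ge0$ and
$\varphi\in K[[t-\tau]]$, we put
\[
 \|\varphi\|_{w,n}
 =\sum_{|\gamma|\le n}|\varphi_\gamma|_w
   \prod_{g=1}^s\beta_{g,w}^{-|\gamma|_g}
\]
when $w$ is Archimedean. Otherwise we replace the sum by a maximum.
These seminorms are submultiplicative.

\begin{lemma}
\label{local:lemma:norms}
There are a constant $c_1$ and numbers $\beta_{g,w}\ge1$ with
$\sum_w\mu_w\log\beta_{g,w}\le c_1h_g$ such that, for all $i$, $w$, $n$
and each entry $\psi$ of $\Psi_i(t)$, we have
\[
 \|z_i(t)-\xi_i\|_{w,n}\le1
 \et
 \|\psi\|_{w,n}\le
 \begin{cases}
  2&\text{if $w\mid\infty$,}\\
  |\sigma_n|_w^{-1}&\text{otherwise.}
 \end{cases}
\]
\end{lemma}

\begin{proof}
Let $c_w$ be a large constant if $w\mid\infty$, and let $c_w=1$
otherwise. Fix a group $g$. After translating $\xi$ to the origin and
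dividing by $(\partial G_j/\partial y_j)(\xi)$, each equation $G_j=0$ of
this group takes the form
\[
 Y=\sum_{(\gamma,l)\neq(0,0),(0,1)}a_{\gamma,l}\,(t-\tau)^\gamma Y^l.
\]
The family $a$ of all these coefficients has height $O(h_g)$. By
induction, the coefficient of $(t-\tau)^\gamma$ in the solution $Y$ is a
polynomial over $\bZ$ in $a$, of degree less than $2|\gamma|$. By the
method of majorants, its length grows at most exponentially with
$|\gamma|$. So, for $i\in J_g$ and $\gamma\neq0$, the coefficient of
$(t-\tau)^\gamma$ in $z_i(t)$ has absolute value at most
$(c_w\max\{1,|a|_w\}^2)^{|\gamma|}$. We put
\[
 \rho_w=c_w^{-1}\min_{i\in J_g}
   \frac{\min\{1,|S(\xi_i)|_w\}}{\max\{1,|\xi_i|_w\}^{c_0}}
 \et
 \beta_{g,w}=c_w^2\,\rho_w^{-1}\max\{1,|a|_w\}^2.
\]
Then $\sum_w\mu_w\log\beta_{g,w}=O(h_g)$ and
$\|z_i(t)-\xi_i\|_{w,n}\le\rho_w\le1$.

It follows that $S(z_i(t))/S(\xi_i)-1$ has seminorm at most $1/2$ if
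$w\mid\infty$, and at most $1$ otherwise. As it has no constant term,
the seminorm of $S(\xi_i)/S(z_i(t))$ is at most $2$ in the first case
and at most $1$ in the second. We write the term of index $l$ in
\eqref{local:eq:Psi} as
\[
 \frac{(S^lA_l)(z_i)}{l!}\Big(\frac{\xi_i-z_i}{S(z_i)}\Big)^l.
\]
For $l\le n$, Theorem \ref{res:thm:Chudnovsky} bounds the seminorms of
its entries by $2^{-l}$ if $w\mid\infty$, and by $|\sigma_n|_w^{-1}$
otherwise. The terms with $l>n$ have seminorm zero.
\end{proof}

\begin{lemma}
\label{local:lemma:disk}
There is a constant $c_2$ such that $z(t)$, $\Psi(t)$ and $F(z(t))$ are
analytic on the closed polydisk $U\subset\bC_v^r$ with center $\tau$ and
radius $e^{-c_2h_g}$ in the block $t^{(g)}$. On $U$, we have
\[
 |z_i(t)|_v\le2|\xi_i|_v\quad(1\le i\le m)
 \et
 \Psi(t)F(z(t))=F(\xi).
\]
\end{lemma}

\begin{proof}
We have $\beta_{g,v}\le e^{dc_1h_g}$, and $|\xi_i|_v\ge e^{-dh_g}$ for
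$i\in J_g$. If $v\nmid\infty$, we also have
$|\sigma_n|_v^{-1}\le c_0^n$. So, for $c_2=dc_1+d+1$,
Lemma \ref{local:lemma:norms} shows that $z(t)$ and $\Psi(t)$ converge on
$U$ with $|z_i(t)-\xi_i|_v\le|\xi_i|_v$. Since $|\xi_i|_v$ tends to
zero, $F(z(t))$ is also analytic on $U$. The last equality holds at
$t=\tau$, and the partial derivatives of its left hand side vanish.
\end{proof}

\section{A linear form attached to the relation}
\label{sec:form}

Let $X=(X_1,\dots,X_M)$ be a row of new variables. A subscript $k$
indicates polynomials that are homogeneous of degree $k$ in $X$. For
$P\in K[z][X]_k$, we put
\[
 P^*(t,X)=P\big(z(t),X\Psi(t)\big),
\]
and we define
\[
 I_k=\{P\in K[z][X]_k\,;\,P^*(t,\ell)=0\},
 \qquad
 \cQ_k=K[z][X]_k/I_k.
\]
Sending $P\in\cQ_k$ to $P^*(t,\ell)T^k$ embeds the graded ring
$\cQ=\bigoplus_k\cQ_k$ into $K[[t-\tau]][T]$. So $\cQ$ is a domain and
remains one after any finite extension of $K$. The zero set $Z$ of all
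the $I_k$ is therefore a geometrically irreducible variety. It contains
$(\xi,\ell)$ and, by Lemma \ref{variety:lemma:origin}, it contains
$(0,0)$.

As $I_0$ contains the $G_j$, each $\cQ_k$ is a finitely generated
torsion-free $K[t]$-module. Its rank $q_k$ satisfies
\begin{equation}
 \label{form:eq:rank}
 1\le q_k\le q\,(k+1)^M.
\end{equation}

Let $E\in K[z]$ be the product of all the $S(z_i)$ and all the
$\partial G_j/\partial y_j$. Then $E(\xi)\neq0$, and the chain rule
provides derivations $\cD_1,\dots,\cD_r$ of $K[z,X]$, preserving the
degree in $X$, such that
\begin{equation}
 \label{form:eq:derivations}
 (\cD_aP)^*=E(z(t))\,\frac{\partial P^*}{\partial t_a}
 \qquad(1\le a\le r).
\end{equation}
Each of them maps $I_k$ into itself.

Finally, we put
\[
 u=XF(z)\in K[[z]][X]_1
 \et
 u_0=XF(\xi)\in\bC_v[X]_1.
\]
Lemma \ref{local:lemma:disk} says that $u^*(t,X)=u_0$ for $t\in U$, and
\eqref{local:eq:relation} says that $u_0(\ell)=0$. The next statement is
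where we use the hypothesis that $\Lambda$ does not lift.

\begin{proposition}
\label{form:prop}
For each $k\in\bN$, there is a linear form $\lambda$ on
$\bC_v[X]_{k+1}$ such that
\begin{itemize}
\item[(i)] $\lambda(u_0Q)=Q(\ell)$ for each $Q\in\bC_v[X]_k$;
\item[(ii)] $\lambda(P^*(t,X))=0$ for each $P\in I_{k+1}$ and each
 $t\in U$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $V$ be the $\bC_v$-span of the polynomials $P(\xi,X)$ with
$P\in I_{k+1}$. We claim that $Q(\ell)=0$ whenever $u_0Q\in V$.

Suppose on the contrary that $u_0Q\in V$ and $Q(\ell)\neq0$. Let
$U'\subseteq U$ be a polydisk centered at $\tau$ on which $E(z(t))$ and
$\det\Psi(t)$ do not vanish. A point of $Z(\bC_v)$ close enough to
$(\xi,\ell)$ satisfies the equations $G_j=0$. So it can be written as
$(z(t'),x\Psi(t'))$ with $t'\in U'$ and with $x$ so close to $\ell$ that
$Q(x)\neq0$. For $P\in I_{k+1}$, all iterated images of $P$ under the
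$\cD_a$ vanish at this point. By \eqref{form:eq:derivations}, the Taylor
series of $P^*(t,x)$ at $t'$ is zero. Hence this function vanishes on
$U'$, and $P(\xi,x)=P^*(\tau,x)=0$. Thus all elements of $V$ vanish at
$x$, and so $u_0(x)=0$. Since $u^*=u_0$, we conclude that $u$ vanishes on
a neighborhood of $(\xi,\ell)$ in $Z(\bC_v)$.

Now choose an irreducible curve in $Z$, over $\Qbar$, passing through
$(\xi,\ell)$ and $(0,0)$ (see \cite[\S6]{Mu}). Let $C$ be its
normalization, and let $o$ and $o'$ be points of $C$ above these two
points. We take for $x_i$ the function $z_i$ on $C$, and for the
coefficients of $\tilde\Lambda$ the functions $X_1,\dots,X_M$ on $C$.
This lifts $\Lambda$ to a curve with $\deg\tilde\Lambda\le\delta$,
against our hypothesis. The claim is proved.

By the claim, there is a linear form $\lambda$ which satisfies (i) and
vanishes on $V$. For $P\in I_{k+1}$, the analytic function
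$\lambda(P^*(t,X))$ vanishes at $\tau$. The same holds for the iterated
images of $P$ under the $\cD_a$. By \eqref{form:eq:derivations}, its
Taylor series at $\tau$ is therefore zero, and (ii) follows.
\end{proof}

\section{Construction of an auxiliary polynomial}
\label{sec:aux}

We fix a positive integer $\theta$, independent of $\nu$, with
\begin{equation}
 \label{aux:eq:theta}
 \kappa_1\theta>c_2+d\,(c_1+m^2),
\end{equation}
and we put $\eta=1/(3(m\theta)^m)$. In this section, we work at the
origin. Let
\[
 \hQ=\bigoplus_k\hQ_k=\cQ\otimes_{K[z]}K[[z]].
\]
We view $u$ as an element of $\hQ_1$. As the $t_a$ are linear forms in
$z$, the ring $K[[t]]$ is contained in $K[[z]]$.

\begin{lemma}
\label{aux:lemma:rank}
There is a bounded integer $k\ge1$ such that
$\cM=u\hQ_k/u^2\hQ_{k-1}$ is a finitely generated $K[[t]]$-module of
rank at most $\eta q_k$.
\end{lemma}

\begin{proof}
The ring $B\otimes_{K[t]}K[[t]]$ is the product of the completions of
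$B$ at its maximal ideals above $t=0$, and the origin is one of them. So
$\hQ$ is a direct factor of the graded ring $\cQ\otimes_{K[t]}K[[t]]$. In
particular, $\hQ_j$ is finitely generated over $K[[t]]$, of rank at most
$q_j$.

Let $L$ be the field of fractions of $K[[t]]$, and let
$\cR=\hQ\otimes_{K[[t]]}L$. Since $\cQ$ is a domain of characteristic
zero, the ring $\cQ\otimes_{K[t]}L$ is reduced, and so is its factor
$\cR$. Hence $u^2x=0$ implies $ux=0$ in $\cR$. Upon putting
$p_j=\dim_Lu\cR_j\le q_j$, we find that $u^2\cR_{j-1}$ has dimension
$p_{j-1}$. Thus $u\hQ_j/u^2\hQ_{j-1}$ has rank $p_j-p_{j-1}$.

Suppose that this rank exceeds $\eta q_j$ for $j=1,\dots,k_0$. Then
$p_1\ge1$ and $p_{j-1}<(1-\eta)p_j$ for these $j$. By
\eqref{form:eq:rank}, this gives
\[
 (1-\eta)^{1-k_0}\le p_{k_0}\le q\,(k_0+1)^M,
\]
so $k_0$ is bounded.
\end{proof}

We may assume that $k$ does not depend on $\nu$. We choose $\lambda$ as
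in Proposition \ref{form:prop} for this $k$. We now introduce the main
parameter, a positive multiple $D$ of $h_1\cdots h_s$, and we put
\[
 n_g=D/h_g\quad(1\le g\le s)
 \et
 T_i=\theta n_g\quad(i\in J_g).
\]
We say that an object is \emph{fixed} if it may depend on $\nu$ but not
on $D$. This is the case for $K$, $\xi$, $\ell$, $\lambda$, $\cM$, the
$h_g$, the $\cD_a$, and generators of $I_k$ and $I_{k+1}$. For each
$\nu$, we take $D$ so large that $\log D$, and each of the finitely many
fixed quantities which occur below, is $o(n_s)$. By
\eqref{variety:eq:scales}, we have $n_s\le\cdots\le n_1=o(D)$.

A finite family of polynomials of $K[z,X]$ is \emph{moderate} if its
members have bounded degree in $X$ and degree $O(n_g)$ in the variables
of the group $g$, and if the height of the whole family is $o(D)$. This
property is preserved by sums and products of boundedly many terms, by
multiplication by fixed polynomials of $K[z]$, and by boundedly many
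applications of the $\cD_a$. By Lemma \ref{variety:lemma:normal}, it is
also preserved by passing to normal forms, since
$\sum_gn_g\,o(h_g)=o(D)$.

Let $\ga$ be the ideal generated by $z_1^{T_1},\dots,z_m^{T_m}$, and let
$\tu$ be the polynomial obtained from $u$ by deleting its terms in
$\ga$. Since the $f_j$ are $G$-functions, we have $h(\tu)=O(n_1)$, so
$\tu$ is moderate.

\begin{proposition}
\label{aux:prop}
There exist moderate polynomials $P\in K[z][X]_k$,
$Q\in K[z][X]_{k-1}$ and $R_1,\dots,R_m\in K[z][X]_{k+1}$ such that
$P\notin I_k$ and
\begin{equation}
 \label{aux:eq:Pade}
 \tu P-\tu^2Q-\sum_{i=1}^mz_i^{T_i}R_i\in I_{k+1}.
\end{equation}
Moreover, $P$ has degree at most $mn_g+O(1)$ in the variables of the
group $g$.
\end{proposition}

\begin{proof}
Among the products of a basis monomial of $B$ by a monomial of degree
$k$ in $X$, choose $q_k$ whose classes in $\cQ_k$ are linearly
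independent over $K[t]$. Multiply them by all monomials in $t$ whose
exponents in the block $t^{(g)}$ are less than $n_g$, for each $g$. The
resulting polynomials span a $K$-vector space $\cP$ with
\[
 \cP\cap I_k=0
 \et
 \dim\cP=q_k\prod_{g=1}^sn_g^{r_g}.
\]
Its elements satisfy the required bound on the degree.

We first count the solutions. Let $\gb$ be the ideal of $K[[t]]$
generated by the powers $t_a^{b_a}$, where $b_a=m\theta n_g$ for $t_a$
in the block $t^{(g)}$. Then $\gb\subseteq\ga K[[z]]$. Choose a free
submodule of $\cM$ of maximal rank. The quotient of $\cM$ by it has a
fixed number of generators and is annihilated by a fixed non-zero series
$\psi$. If $t^\gamma$ is the initial monomial of $\psi$, then
\[
 \dim_KK[[t]]/(\psi,\gb)\le\prod_ab_a-\prod_a(b_a-\gamma_a).
\]
By Lemma \ref{aux:lemma:rank} and the choice of $D$, it follows that
\[
 \dim_K\cM/\gb\cM
 \le(\eta q_k+o(1))\prod_{g=1}^s(m\theta n_g)^{r_g}
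 \le\frac12\dim\cP.
\]
So the class of $uP$ in $\cM/\gb\cM$ is zero for all $P$ in a subspace
$\cP'$ of $\cP$ with $\dim\cP'\ge(\dim\cP)/2$.

Let $P\in\cP'$. Since $\hQ/\ga\hQ=\cQ/\ga\cQ$, we have a congruence
\[
 \tu P\equiv\tu^2Q+\sum_lV_lP_l\pmod{\ga}
\]
in $K[z,X]$, where the $P_l$ are fixed generators of $I_{k+1}$ over
$K[z]$, where $V_l\in K[z]$, and where $Q\in K[z][X]_{k-1}$. We may
reduce $Q$ and the $V_l$ modulo $\ga$. As $\ga$ is a monomial ideal,
\eqref{aux:eq:Pade} then holds with polynomials $Q,R_1,\dots,R_m$ of
degree at most $(m+2)T_j$ in each $z_j$. In other words, the class of
$\tu P$ belongs to the $K$-subspace $\cS$ of $\cQ_{k+1}$ spanned by the
classes of
\begin{equation}
 \label{aux:eq:generators}
 \tu^2z^\gamma X^\alpha
 \et
 z_i^{T_i}z^\gamma X^{\alpha'},
\end{equation}
where $|\alpha|=k-1$, $|\alpha'|=k+1$, $1\le i\le m$, and
$\gamma_j\le(m+2)T_j$ for each $j$.

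The family \eqref{aux:eq:generators} is moderate. Its normal forms have
degree $O(n_g)$ in $t^{(g)}$, so $\dim\cS=O(\dim\cP)$. We extract from
it a basis of $\cS$. We then consider the linear system which expresses
that the class of $\tu P$, with $P\in\cP$, is a combination of this
basis. It has $\dim\cP+\dim\cS=O(\dim\cP)$ unknowns, its space of
solutions has dimension at least $(\dim\cP)/2$, and each non-zero
solution has $P\neq0$.

Since $\cQ_{k+1}$ is torsion-free, there is a fixed $K[t]$-linear map
from $B[X]_{k+1}$ to $K[t]^{q_{k+1}}$ whose kernel is the image of
$I_{k+1}$. We write our system by taking normal forms, applying this
map, and equating the coefficients of the monomials in $t$. Its matrix
then has height $o(D)$. Theorem \ref{res:thm:Siegel} gives a non-zero
solution of height $o(D)$, which provides the required polynomials.
\end{proof}

\section{A multiplicity estimate}
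\label{sec:mult}

With $P$ as in Proposition \ref{aux:prop}, we form the non-zero series
\[
 \varphi(t)=P^*(t,\ell)\in K[[t-\tau]].
\]
The goal of this section is the following bound.

\begin{proposition}
\label{mult:prop}
We have $\ind\varphi\le D$.
\end{proposition}

We first replace $\varphi$ by a polynomial.

\begin{lemma}
\label{mult:lemma}
There is a non-zero moderate polynomial $\Delta\in K[t]$ with
$\ind\Delta\ge\ind\varphi-o(D)$.
\end{lemma}

\begin{proof}
Let $\bK$ be the field of fractions of $\cQ_0$. The substitution
$z=z(t)$ embeds it into the field of fractions $\bK'$ of $K[[t-\tau]]$.
The derivations $\cD_a$ act on $\bK[X]_k$, whose dimension $M_k$ over
$\bK$ is bounded. Consider the subspace spanned by $I_k$ and by the
iterated images of $P$ under the $\cD_a$, including $P$ itself. It is
stable under the $\cD_a$. It has a basis $P_1,\dots,P_p$ which contains
$P$, and whose members are either fixed elements of $I_k$ or images of
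$P$ under fewer than $M_k$ derivations. These polynomials are moderate,
and \eqref{form:eq:derivations} gives
\begin{equation}
 \label{mult:eq:index}
 \ind P_j^*(t,\ell)\ge\ind\varphi-M_kh_s
 \qquad(1\le j\le p).
\end{equation}

Put $\omega=P_1\wedge\cdots\wedge P_p$ and
$\omega^*=P_1^*\wedge\cdots\wedge P_p^*$. In the basis formed from the
monomials in $X$, their coordinates lie in $K[[t-\tau]]$. They are
related by a matrix which is invertible over this ring, because
$\Psi(\tau)=I$. By \eqref{form:eq:derivations}, the $\bK'$-span of the
$P_j^*$ is stable under each $\partial/\partial t_a$. Hence
$\partial\omega^*/\partial t_a$ is proportional to $\omega^*$, and the
ratios of the coordinates of $\omega^*$ are constant. This means that
\[
 \omega^*=\psi\,\omega_0
\]
for some $\psi\in K[[t-\tau]]$ and some $\omega_0$ with coordinates
in $K$.

We contract $\omega^*$ with the linear form given by evaluation at
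$X=\ell$. The result is
\[
 \sum_{j=1}^p(-1)^{j-1}P_j^*(t,\ell)\,
 P_1^*\wedge\cdots\wedge\widehat{P_j^*}\wedge\cdots\wedge P_p^*.
\]
It is non-zero because $\varphi\neq0$, and it is the product of $\psi$
by a constant vector. By \eqref{mult:eq:index}, we deduce that
$\ind\psi\ge\ind\varphi-M_kh_s$. All coordinates of $\omega$ are
multiples of $\psi$. So some minor $\Delta_0\in K[z]$ of order $p$ of the
matrix of coefficients of $P_1,\dots,P_p$ satisfies
\[
 \Delta_0(z(t))\neq0
 \et
 \ind\Delta_0(z(t))\ge\ind\varphi-M_kh_s.
\]
This minor is moderate.

Let $\Delta\in K[t]$ be the non-zero coefficient of lowest degree in the
characteristic polynomial of multiplication by $\Delta_0$ on $B$. The
entries of the matrix of this map are read from the normal forms of the
products of $\Delta_0$ by the basis monomials, so $\Delta$ is moderate.
By the Cayley--Hamilton theorem, $\Delta_0(z(t))$ is a non-zero root of
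this characteristic polynomial in the domain $K[[t-\tau]]$. Therefore it
divides $\Delta$ in this ring. The conclusion follows since $M_kh_s$ is
fixed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mult:prop}]
Suppose that $\ind\varphi>D$ along a subsequence. Then the polynomial
$\Delta$ of the lemma has index at least $D/2$. There is a constant
$c_3\in\bN_+$ such that its degree in $t^{(g)}$ is at most
$L_g=c_3n_g$. Since
\[
 \sum_{g=1}^s\frac{|\gamma|_g}{L_g}=\frac{\|\gamma\|}{c_3D},
\]
it satisfies the vanishing hypothesis of Theorem \ref{res:thm:product}
with $\epsilon=1/(2c_3)$. Moreover, $L_s$ and the ratios
$L_g/L_{g+1}=h_{g+1}/h_g$ tend to infinity. So there are an index $g$,
which we may take independent of $\nu$, and a non-zero $G\in K[t^{(g)}]$
of bounded degree such that $G(\tau^{(g)})=0$ and
\[
 h(G)=O\Big(\frac{n_1+h(\Delta)}{n_g}\Big)
     =o\Big(\frac{D}{n_g}\Big)=o(h_g).
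\]
Thus $G$ is tame, against Lemma \ref{variety:lemma:coord} (ii).
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

By Proposition \ref{mult:prop}, the series $\varphi$ has a non-zero
coefficient $\varphi_\gamma\in K$ with $\|\gamma\|\le D$. In particular,
$|\gamma|\le n_1$. We estimate its height and its absolute value at $v$.

\begin{lemma}
\label{proof:lemma:height}
We have $h(\varphi_\gamma)\le(c_1+m^2)D+o(D)$.
\end{lemma}

\begin{proof}
For each place $w$, we have
\[
 |\varphi_\gamma|_w
 \le\|\varphi\|_{w,n_1}\prod_{g=1}^s\beta_{g,w}^{|\gamma|_g}.
\]
The product contributes at most $c_1\|\gamma\|\le c_1D$ to the height.
We bound the seminorm of $\varphi=P(z(t),\ell\Psi(t))$ term by term,
using Lemma \ref{local:lemma:norms}. The coefficients of $P$, the number
of its terms and the fixed row $\ell$ contribute $o(D)$. The entries of
the $\Psi_i(t)$ occur with total degree at most $k\delta$, so they
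contribute at most $k\delta\log(2\sigma_{n_1})=O(n_1)$. Finally,
$\|z_i(t)\|_{w,n_1}$ is at most $\max\{1,|\xi_i|_w\}$, up to a factor
$2$ when $w\mid\infty$. So the monomials in $z(t)$ contribute at most
\[
 \sum_{g=1}^s\big(mn_g+O(1)\big)\big(|J_g|\,h_g+\log2\big)=m^2D+o(D).
 \qedhere
\]
\end{proof}

\begin{lemma}
\label{proof:lemma:small}
We have $\log|\varphi_\gamma|_v\le(c_2-\kappa_1\theta)D+o(D)$.
\end{lemma}

\begin{proof}
Let $t\in U$. By Proposition \ref{form:prop} (i), we have
$\lambda(u_0P^*)=\varphi(t)$ and
$\lambda(u_0^2Q^*)=u_0(\ell)Q^*(t,\ell)=0$. Since $u^*=u_0$, this gives
\[
 \varphi(t)=\lambda\big((uP-u^2Q)^*\big).
\]
By \eqref{aux:eq:Pade} and Proposition \ref{form:prop} (ii), we deduce
that $\varphi(t)=\lambda(R^*)$, where
\[
 R=(u-\tu)\big(P-(u+\tu)Q\big)+\sum_{i=1}^mz_i^{T_i}R_i.
\]
The coefficient of $z^\alpha$ in $u$ has absolute value at most
$c^{|\alpha|+1}$ at $v$, for a constant $c\ge1$. By
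Lemma \ref{local:lemma:disk} and \eqref{variety:eq:scales}, we have
$c|z_i(t)|_v\le1/2$ and, for $i\in J_g$,
\[
 \big(c|z_i(t)|_v\big)^{T_i}
 \le\big(2ce^{-\kappa_1h_g}\big)^{\theta n_g}
 =e^{-\kappa_1\theta D+o(D)}.
\]
Since each term of $u-\tu$ is divisible by some $z_i^{T_i}$, the same
bound holds for the coefficients of this linear form in $X$ at $z=z(t)$.
As $P$, $Q$ and the $R_i$ are moderate, it also holds for the
coefficients of $R(z(t),X)$. The form $\lambda$ and the supremum of
$|\Psi(t)|_v$ on $U$ are fixed. Hence
\[
 \sup_{t\in U}|\varphi(t)|_v\le e^{-\kappa_1\theta D+o(D)}.
\]
By Cauchy's inequalities, $|\varphi_\gamma|_v$ is at most
$e^{c_2\|\gamma\|}$ times this supremum.
\end{proof}

Combining the two lemmas with \eqref{res:eq:Liouville}, we obtain
\[
 (\kappa_1\theta-c_2)D\le d\,(c_1+m^2)D+o(D).
\]
This contradicts \eqref{aux:eq:theta} and completes the proof of
Theorem \ref{res:main}.

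\section{Two special cases}
\label{sec:special}

To deduce the propositions of the introduction, we must rule out
functional relations on an arbitrary curve through the origin. Suppose
that a non-zero polynomial $\Lambda$ lifts to a curve $C$, with the
notation of \S\ref{subsec:main}. The functions $f_j\circ x_i$ satisfy a
linear differential system on $C$, possibly inhomogeneous, obtained by
pulling back $A$ under each $x_i$. We fix an embedding of $\Qbar$ into
$\bC$. For a base point in $C(\bC)$, we denote by $\Gamma$ the Zariski
closure of the monodromy group of this system. It acts on $\bC^{mN}$ by
affine maps.

\begin{lemma}
\label{special:lemma}
For a general base point, there is a point of $\bC^{mN}$ with non-zero
coordinates whose orbit under $\Gamma$ is not Zariski dense.
\end{lemma}

\begin{proof}
The polynomials over $\Qbar(C)$ which vanish on the germs
$f_j\circ x_i$ at $o$ form a prime ideal. It contains
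$\tilde\Lambda\neq0$ and is stable under the derivation defined by the
system. It does not contain $\prod Y_{ij}$, because the $x_i$ are not
constant. Choose generators of this ideal. Above each point of a dense
open subset of $C$, they define a proper algebraic subset of $\bC^{mN}$
on which $\prod Y_{ij}$ does not vanish identically. After shrinking this
open subset, the values of the generators along any solution of the
system satisfy a homogeneous linear differential system without
singularities on it. So these algebraic subsets are stable under
monodromy, and hence under $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intro:prop:polylog}]
Theorem \ref{res:main} applies to $f_k=\Li_k$ $(1\le k\le N)$. Suppose
that a non-zero relation lifts to a curve. By
Lemma \ref{special:lemma}, we reach a contradiction if we show that
$\Gamma$ acts transitively. The system is
\[
 dY_{i1}=\frac{dx_i}{1-x_i},
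 \qquad
 dY_{ik}=Y_{i,k-1}\frac{dx_i}{x_i}\quad(2\le k\le N).
\]
So $\Gamma$ is unipotent, and its orbits are closed
\cite[Proposition 4.10]{Bor}. It suffices to find an orbit of
dimension $mN$.

If a product $\prod(1-x_i)^{a_i}$ with $a_i\in\bZ$ is constant, then its
value at $o'$ shows that it is $1$, and its value at $o$ shows that all
$a_i$ are zero. Hence the divisors of the functions $1-x_i$ on the
projective model of $C$ are linearly independent. Monodromy acts on
$(Y_{11},\dots,Y_{m1})$ by translations, and we deduce that these span
$\bC^m$. Thus every orbit of $\Gamma$ projects onto $\bC^m$.

Consider the solution $(\Li_k\circ x_i)$ which is holomorphic near $o'$.
We take the base point near $o'$, and we let $V$ be the tangent space to
the orbit of this solution at the solution itself. By the above, $V$
projects onto $\bC^m$. A small loop around $o'$ fixes the solution. The
linear part of its monodromy is $\exp(2\pi\sqrt{-1}\,\mathcal{N})$, where
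\[
 (\mathcal{N}Y)_{i1}=0
 \et
 (\mathcal{N}Y)_{ik}=\ord_{o'}(x_i)\,Y_{i,k-1}\quad(2\le k\le N).
\]
So $V$ is stable under the nilpotent map $\mathcal{N}$. Since
$\ord_{o'}(x_i)>0$ for each $i$, the image of $\mathcal{N}$ is the kernel
of the projection to $\bC^m$. Therefore
$\bC^{mN}=V+\mathcal{N}\bC^{mN}$, and by iteration $V=\bC^{mN}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intro:prop:two}]
The numbers $1/a$ and $1/b$ are $1$-small at the real place. By
Proposition \ref{intro:prop:polylog}, it suffices to check that $1-1/a$
and $1-1/b$ are multiplicatively independent. Replacing $a$ by $1-a$
inverts the first of these numbers, and likewise for $b$. So we may
assume that $a$ and $b$ are distinct integers $\ge2$. Then $(a-1)/a$ and
$(b-1)/b$ are distinct numbers in $(0,1)$, and neither is a perfect power
in $\bQ$. Hence they are multiplicatively independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intro:prop:elliptic}]
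The series $f$ satisfies the Picard--Fuchs equation of the Legendre
family, whose monodromy group has finite index in $\SL_2(\bZ)$. So
Theorem \ref{res:main} applies to $f_1=f$ and $f_2=f'$. Suppose that a
non-zero relation lifts to a curve. Let $C^\circ$ be the open subset of
$C$ where no $x_i$ takes the value $0$ or $1$. It contains $o$.

The group $\Gamma$ lies in $\SL_2(\bC)^m$. It maps onto each factor
because the $x_i$ are not constant. By Lemma \ref{special:lemma}, it is a
proper subgroup. By the lemmas of Goursat and Ribet
\cite[pp.~790--791]{Ri}, there are indices $i\neq j$ such that the image
of its Lie algebra in the factors $i$ and $j$ is the graph of an
automorphism of $\mathfrak{sl}_2$. This automorphism is inner. So the
local systems $H^1(E_{x_i},\bC)$ and $H^1(E_{x_j},\bC)$ become isomorphic
on a connected finite \'etale cover of $C^\circ$, where they remain
irreducible.

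On this cover, the morphisms between the corresponding rational local
systems form a $\bQ$-vector space of dimension one. By the theorem of the
fixed part \cite[\S4.1]{De}, it is a Hodge substructure of weight zero,
and so it has type $(0,0)$. Taking the fiber at a point above $o$, we
find that $E_{\xi_i}$ and $E_{\xi_j}$ are isogenous, against the
hypothesis.
\end{proof}

\end{document}
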